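# Reducing polylogarithms of weight 2k to k−1 variables, and the depth conjecture in weight 8, depth 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dan showed that multiple polylogarithms of weight $n$ reduce to functions of $n-2$ variables. Rudenko lowered this to $\lfloor n/2\rfloor$, which is optimal for a general polylogarithm. We treat the next reduction in every even weight $2k$. The iterated truncated cobracket is the only obstruction to expressing a combination through polylogarithms of depth at most $k-1$ and one further explicit function of $k-1$ variables. For $k=4$ we show that this function also has lower depth. This proves Goncharov's depth conjecture in weight 8, depth 4.

## 1. Introduction

Let $F$ be a field of characteristic zero. Let $\mathcal L_n(F)$ be the weight $n$ part of the Lie coalgebra of multiple polylogarithms modulo products, as defined in [MR, §2] and [Ch2, §2]. Let $\mathcal D_d\mathcal L_n$ be the span of the polylogarithms $\mathrm{Li}_{n_0;n_1,\dots,n_d}(a_1,\dots,a_d)$ of depth at most $d$, and put $\mathcal B_2=\mathcal L_2$. Dropping the weight one components of the cobracket and iterating gives a map
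$$\overline\Delta^{[k-1]}:\mathcal L_{2k}(F)\longrightarrow \mathrm{CoLie}_k(\mathcal B_2(F)).$$
The target is $\mathcal B_2^{\otimes k}$ modulo shuffle products. The map kills $\mathcal D_{k-1}\mathcal L_{2k}$.

### Previous results

Dan [Da] proved that $\mathcal L_n=\mathcal D_{n-2}\mathcal L_n$ for $n\ge3$; see also [Ch1]. Rudenko [Ru] proved that $\mathcal L_n=\mathcal D_{\lfloor n/2\rfloor}\mathcal L_n$, and this bound is sharp. What remains is to decide which combinations reduce further.

Goncharov's depth conjecture [Go, Conjecture 7.6] predicts, in weight $2k$ and depth $k$, that
$$\ker\overline\Delta^{[k-1]}=\mathcal D_{k-1}\mathcal L_{2k}.\tag{$\mathrm{DC}_k$}$$
To my knowledge, only two cases with $k\geq 2$ were known.

* $\mathrm{DC}_2$, the question raised at the end of [Da], was proved by Gangl [Ga]. Goncharov and Rudenko [GR] gave another proof.
* $\mathrm{DC}_3$ was proved by Matveiakin and Rudenko [MR] modulo certain two-term symmetries. Charlton [Ch2] then proved those symmetries.

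Charlton formulates three conjectures about $\mathrm{Li}_{k;1,\dots,1}(a_1,\dots,a_k)$ modulo lower depth.

* **Nielsen formula:** it vanishes when some $a_i=1$.
* **Zagier formulae:** it changes sign under $a_i\mapsto1-a_i$ and under $a_i\mapsto1/a_i$.
* **Gangl formula:** it satisfies the five-term relation in each $a_i$.

The last is equivalent to $\mathrm{DC}_k$; see [MR, Conjecture 1.3].

### New results

Let $\mathcal N_k\subset\mathcal L_{2k}(F)$ be spanned by the values of the function of $k-1$ variables
$$\mathrm{Li}_{k;1,\dots,1}(a_1,\dots,a_{k-1},1).$$

**Theorem A.** *For every $k\ge2$, the map $\overline\Delta^{[k-1]}$ induces an isomorphism*
$$\mathcal L_{2k}(F)\big/(\mathcal D_{k-1}\mathcal L_{2k}+\mathcal N_k)\ \xrightarrow{\ \sim\ }\ \mathrm{CoLie}_k(\mathcal B_2(F)).$$
*Thus every element killed by $\overline\Delta^{[k-1]}$ is a combination of polylogarithms in at most $k-1$ variables. The Zagier and Gangl formulae hold modulo $\mathcal N_k$ for all $k$, and $\mathrm{DC}_k$ is equivalent to the Nielsen formula.*

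**Theorem B.** *We have $\mathcal N_4\subset\mathcal D_3\mathcal L_8$. Hence $\mathrm{DC}_4$ holds:*
$$\mathcal L_8(F)/\mathcal D_3\mathcal L_8(F)\cong\mathrm{CoLie}_4(\mathcal B_2(F)).$$

I do not prove the Nielsen formula for $k\ge5$, so $\mathrm{DC}_k$ itself remains open there.

The general strategy comes from [GR], [MR] and [Ch2]. One degenerates the functional equation of quadrangular polylogarithms until incompatible symmetries appear. The new ingredient is a family of "ladder" degenerations. They give relations in the last two arguments while the other $k-2$ arguments stay fixed. A Lie algebra argument then spreads these relations to all arguments. No computer calculation is used.

## 2. Notation and quoted results

Fix $k\ge2$ and put $G=\mathcal L_{2k}/\mathcal D_{k-1}\mathcal L_{2k}$. Let $W$ be the $\mathbb Q$-vector space with basis $[a]$, $a\in F^\times$. The *word* $[a_1|\cdots|a_k]\in G$ is the class of $\mathrm{Li}_{k;1,\dots,1}(a_1,\dots,a_k)$. We extend this notation linearly to $W^{\otimes k}$. Put
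$$\mathrm{cr}(p,q,r,s)=\frac{(p-q)(r-s)}{(q-r)(s-p)},\qquad \{p,q,r,s\}=[\mathrm{cr}(p,q,r,s)],\qquad \iota[a]=-[1/a].$$

Place distinct points $p_0,\dots,p_{2k+1}\in\mathbb P^1(F)$ at the vertices of a convex polygon. A quadrangulation has $k$ quadrangles. We root its dual tree at the quadrangle containing the side $p_0p_{2k+1}$. The quadrangle $q$ with vertices $i_0<i_1<i_2<i_3$ has the letter
$$\ell(q)=\iota^{i_0}\{p_{i_0},p_{i_1},p_{i_2},p_{i_3}\}.$$
Define
$$T(p)=\sum_{\text{quadrangulations}}\ \sum_{(q_1,\dots,q_k)}[\ell(q_1)|\cdots|\ell(q_k)]\in G.\tag{1}$$
The inner sum runs over the orderings in which every quadrangle comes after its parent. For $k=2$, writing only indices,
$$T=[\{0345\}|\{0123\}]+[\{0145\}|\iota\{1234\}]+[\{0125\}|\{2345\}].$$

We use the following known facts.

**(F1) Specialization** [MR, §2]. The space $\mathcal L_n$ is spanned by cyclically symmetric correlators $\mathrm{Cor}(x_0,\dots,x_n)$. A correlator with at most $k$ nonzero entries has depth at most $k-1$.

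There is a depth-preserving map $\mathrm{Sp}:\mathcal L_n(F(t))\to\mathcal L_n(F)$. It divides the entries of a correlator by $t^m$, where $m$ is their least valuation, and then sets $t=0$. It sends $[a_1(t)|\cdots|a_k(t)]$ to $[a_1(0)|\cdots|a_k(0)]$, where a word with a letter $0$ or $\infty$ is read as zero.

**(F2) Shuffles and inversion** ([Ru, Proposition 3.10], [Ch2, §2]; see also [CMRR, Lemma 38]). The map $W^{\otimes k}\to G$ kills shuffle products of nonempty words. It is invariant under $\iota^{\otimes k}$.

**(F3) Quadrangulation formula** ([Ru, Theorem 1.2], [MR, §3], [Ch2, §3]). The quadrangular polylogarithm is
$$\mathrm{QLi}_{2k}(p_0,\dots,p_{2k+1})=(-1)^{k+1}\sum(-1)^{\#\{j:\ i_j\text{ even}\}}\,\mathrm{Cor}(p_{i_0},\dots,p_{i_{2k}}).$$
The sum runs over the nondecreasing sequences that contain each even index at most once and meet each pair $\{2j,2j+1\}$. For distinct $p_i\in F$, its class in $G$ is $\pm T(p)$, with a sign depending only on $k$.

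**(F4) Generators and cobracket** ([Ru], [MR, Propositions 2.4 and 4.1], [Ch2, §2]). The words span $G$. The map $\overline\Delta^{[k-1]}$ sends $[a_1|\cdots|a_k]$ to a fixed nonzero multiple of $\mathrm{Li}_2(a_1)\otimes\cdots\otimes\mathrm{Li}_2(a_k)$. The map $[a]\mapsto\mathrm{Li}_2(a)$ identifies $\mathcal B_2$ with the quotient of $W$ by $[1]$ and the five-term elements
$$\Phi(p_0,\dots,p_4)=\sum_i(-1)^i\{p_0,\dots,\widehat{p_i},\dots,p_4\},\qquad p_i\text{ distinct}.$$

By (F1), an identity between words that is proved for independent variables can be specialized to any point where its letters have well-defined values in $\mathbb P^1$.

We also use two standard consequences of the shuffle relations [Re]. First, if $x$ is a letter and $\bar v$ is the reverse of the word $v$, then
$$[u|x|v]=(-1)^{|v|}\,[\,u\sqcup\!\sqcup\,\bar v\,|\,x\,].\tag{2}$$
Second, by Ree's theorem, a homogeneous noncommutative polynomial whose coefficients annihilate all shuffle products is a Lie polynomial.

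## 3. Polygons with repeated vertices

We extend functions of points multilinearly to formal sums of points.

**Lemma 1.** *For distinct $p_i\in F$ we have in $G$, with a sign depending only on $k$,*
$$T(p)=\pm\,\mathrm{Cor}\big((p_1)-(p_0),\,(p_2)-(p_1),\dots,(p_{2k+1})-(p_{2k})\big).$$

*Proof.* Consider
$$X=\mathrm{QLi}_{2k}\big((p_0),\,(p_1)-(p_0),\dots,(p_{2k+1})-(p_{2k})\big).$$
A correlator in (F3) that omits one of the indices $1,\dots,2k+1$ contributes zero to $X$. Only the sequence $(1,\dots,2k+1)$ remains, so $X$ is the right-hand side up to sign.

Expanding $X$ instead gives $\mathrm{QLi}_{2k}(p)$ plus terms $\pm\mathrm{QLi}_{2k}(p')$. In each such $p'$, two adjacent entries are equal and no value occurs more than twice.

Replace $p'_i$ by $p'_i+it$. Every correlator in (F3) involves at least three indices, so it has a nonzero entry at $t=0$. Hence $\mathrm{QLi}_{2k}(p')$ is the specialization of the deformed function. In every quadrangulation, the quadrangle on a side with equal endpoints has cross-ratio tending to $0$ or $\infty$. By (F3) and (F1), $\mathrm{QLi}_{2k}(p')=0$ in $G$. ∎

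Now allow repetitions among the $p_i\in\mathbb P^1(F)$. Call a side or diagonal *collapsed* if its endpoints carry the same point. Define $T(p)$ by (1), summing only over quadrangulations with no collapsed side or diagonal. All cross-ratios that occur then lie in $F^\times$. If the polygon has a collapsed side, then $T(p)=0$.

**Lemma 2.** *Suppose $p$ has at most one collapsed side. If $p(t)$ consists of distinct points and $p(0)=p$, then $\mathrm{Sp}\,T(p(t))=T(p)$.*

*Proof.* Take a quadrangulation with a collapsed side or diagonal. It suffices to find a quadrangle with exactly one collapsed side, since its cross-ratio tends to $0$ or $\infty$.

If no diagonal is collapsed, take the quadrangle on the collapsed side of the polygon. Otherwise the collapsed diagonals form a subforest of the dual tree with at least two leaves. At most one of these leaves contains a collapsed side of the polygon, and any other leaf will do. ∎

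**Proposition 3.** *If cyclically adjacent points of $(p_0,\dots,p_{2k+2})$ are distinct, then in $G$*
$$\sum_{i=0}^{2k+2}(-1)^i\,T(p_0,\dots,\widehat{p_i},\dots,p_{2k+2})=0.\tag{3}$$

*Proof.* For distinct points this is the functional equation of [MR] modulo lower depth. It also follows from Lemma 1, because a cup power of the simplicial cocycle $(p,q)\mapsto(q)-(p)$ is a cocycle. In general, deform to distinct points of $F(t)$ and apply Lemma 2 to each term. ∎

## 4. Ladders

In §§4–6 we work in $\overline G=\mathcal L_{2k}/(\mathcal D_{k-1}\mathcal L_{2k}+\mathcal N_k)$. By (2), every word containing the letter $1$ vanishes there. So letters may be taken in $\overline W=W/\mathbb Q[1]$. We set $\{p,q,r,s\}=0$ in $\overline W$ if the four points are not distinct.

A quadrangle with no collapsed side but with a repeated point has cross-ratio $1$. Hence $T(p)\in\overline G$ is the sum over the *admissible* quadrangulations, those in which every quadrangle has four distinct points.

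Define involutions of $\overline W$ by
$$\sigma[x]=-[1-x],\qquad\tau[x]=-[x/(x-1)].$$
They generate an action of $S_3$, with $\sigma\tau\sigma=\tau\sigma\tau=\iota$. Also
$$\{p,q,s,r\}=-\tau\{p,q,r,s\}.\tag{4}$$

Let $a\ne b$ be two points, and let $c_0,c_1,\dots$ alternate between them. Define the *ladder tensor*
$$\Lambda(x_0,\dots,x_n)=\bigotimes_{i=1}^n\iota^{i-1}\{x_{i-1},x_i,c_i,c_{i-1}\}.$$
Fix $x_n\notin\{a,b\}$. By choosing $x_{n-1},\dots,x_0$ successively, we can make $\Lambda$ equal, up to sign, to any prescribed tensor of letters in $F\setminus\{0,1\}$.

**Lemma 4.**

1. *The polygon $(x_0,\dots,x_{n-1},c_{n+1},\dots,c_0)$ has no admissible quadrangulation.*
2. *The only possible admissible quadrangulation of $(x_0,\dots,x_n,c_n,\dots,c_0)$ is the ladder with quadrangles $(x_{i-1},x_i,c_i,c_{i-1})$.*
3. *In an admissible quadrangulation of $(x_0,\dots,x_{k+1},c_{k-1},\dots,c_0)$, the quadrangle on the side $c_{k-1}c_{k-2}$ is $(x_i,x_j,c_{k-1},c_{k-2})$, where $(i,j)$ is $(k,k+1)$, $(k-2,k+1)$ or $(k-2,k-1)$.*

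*Proof.* Call the sides $c_ic_{i-1}$ *special*. A quadrangle with four distinct points contains at most one special side. If it contains one, its other two vertices are $x$'s.

In (1) there are $n+1$ special sides and only $n$ quadrangles.

In (2) every quadrangle contains a special side. Let $(x_i,x_j,c_n,c_{n-1})$ be the one containing $c_nc_{n-1}$. The regions cut off by $x_ix_j$ and $x_jc_n$ contain no special side, so they are empty. Thus $(i,j)=(n-1,n)$, and we conclude by induction.

In (3) exactly one quadrangle has no special side. So the corresponding two regions contain at most one quadrangle in total. This leaves the three stated cases. ∎

**Lemma 5.** *The map $\overline W^{\otimes k}\to\overline G$ is invariant under $\tau\otimes\sigma\otimes\tau\otimes\cdots$ and under $\sigma\otimes\tau\otimes\sigma\otimes\cdots$.*

*Proof.* Apply (3) to $(x_0,\dots,x_k,c_{k+1},\dots,c_0)$. Omitting an $x_i$ gives zero by Lemma 4(1). Omitting one of $c_1,\dots,c_k$ creates a collapsed side. The remaining two terms give
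$$(-1)^{k+1}[\Lambda]+[\Lambda']=0,$$
where $\Lambda=\Lambda(x_0,\dots,x_k)$ and $\Lambda'$ is the same tensor with $a$ and $b$ exchanged. By (4) and $\iota\tau\iota=\sigma$, we have $\Lambda'=(-1)^k(\tau\otimes\sigma\otimes\cdots)\Lambda$. This proves the first invariance. Conjugating by $\iota^{\otimes k}$ gives the second. ∎

Next apply (3) to $(x_0,\dots,x_{k+1},c_k,\dots,c_0)$, assuming that cyclically adjacent points are distinct. Write
$$(x_{k-2},x_{k-1},x_k,x_{k+1})=(x,y,u,v),\qquad c_{k-1}=a,\qquad c_k=c_{k-2}=b.$$
Let $L$ be the tensor $\Lambda(x_0,\dots,x_{k-2})$ with $\iota^k$ applied to each letter.

**Lemma 6.** *In $\overline G$ we have*
$$\big[L\,\big|\,\{x,v,a,b\}\,\big|\,(1-\sigma)\{x,y,u,v\}\big]+\big[L\,\big|\,\{x,y,a,b\}\,\big|\,\eta\big]=R,\tag{5}$$
*where*
$$\eta=\iota\{y,v,b,a\}-\iota\{y,u,b,a\}+\iota\{y,u,v,a\}-\sigma\iota\{y,u,v,b\}.$$
*Here $R$ is a signed sum of words. In each of them, one letter is an $S_3$-translate of $\{u,v,a,b\}$ and the other letters do not depend on $v$.*

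*Proof.* Apply $\iota^k$ to every letter of every word in (3), as (F2) allows. Put into $R$ all quadrangulations containing the quadrangle formed by $u$, $v$ and the next two vertices. By Lemma 4(2), this accounts for the terms omitting $x_0,\dots,x_{k-1}$. The terms omitting $c_1,\dots,c_{k-1}$ vanish.

By Lemma 4, the rest contribute as follows, including their signs in (3).

* Omitting $u$ gives $(-1)^k[L|\{x,y,a,b\}|\iota\{y,v,b,a\}]$.
* Omitting $v$ gives $(-1)^{k+1}[L|\{x,y,a,b\}|\iota\{y,u,b,a\}]$.
* Omitting $c_k$ gives
$$(-1)^k\big([L|\{x,v,a,b\}|\{x,y,u,v\}]+[L|\{x,y,a,b\}|\iota\{y,u,v,a\}]\big).$$
* Omitting $c_0$ gives the last two words with $a$ and $b$ exchanged throughout, and with sign $+1$.

To the last contribution apply the operator of Lemma 5 that has $\sigma$ in the last place. By (4), this undoes the exchange in the first $k-1$ letters, with a sign for each. The contribution becomes
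$$(-1)^{k-1}\big([L|\{x,v,a,b\}|\sigma\{x,y,u,v\}]+[L|\{x,y,a,b\}|\sigma\iota\{y,u,v,b\}]\big).$$
Add the four contributions and multiply by $(-1)^k$. ∎

## 5. The Zagier formulae

Write $\overline W=W^0\oplus W'$, where $W^0$ is the space of $S_3$-invariants and
$$W'=(1-\sigma)\overline W+(1-\tau)\overline W.$$

**Proposition 7.** *A word with a letter in $W'$ vanishes in $\overline G$.*

*Proof.* Let
$$K=\{\xi\in\overline W^{\otimes2}:\ [w|\xi]=0\text{ in }\overline G\text{ for all }w\in\overline W^{\otimes(k-2)}\},$$
and write $\equiv$ for congruence modulo $K$. The involutions $A=\sigma\otimes\tau$ and $B=\tau\otimes\sigma$ generate a group $\Gamma\cong S_3$, with $ABA=BAB=\iota\otimes\iota$. By Lemma 5, $K$ is $\Gamma$-stable.

**Step 1: a relation in two letters.** Put $z(q)=(1-\sigma)[q]=[q]+[1-q]$. For $g_1+g_2+g_3=1$ with all $g_i\ne0,1$, and for $\{i,j,l\}=\{1,2,3\}$, put
$$Z_i=[1-g_i]\otimes z\Big(\frac{g_j}{g_j+g_l}\Big).$$
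This does not depend on the order of $j$ and $l$.

In (5) take
$$u=a=\infty,\qquad b=0,\qquad x=1,\qquad y=g_1+g_2,\qquad v=g_1.$$
Then $R=0$, and the two middle terms of $\eta$ vanish. The remaining letters are
$$\{x,v,a,b\}=[1-g_1],\qquad \{x,y,u,v\}=\Big[\frac{g_3}{g_2+g_3}\Big],\qquad\{x,y,a,b\}=[g_3],$$
$$\eta=-[-g_1/g_2]-[-g_2/g_1].$$
Since $L$ is arbitrary, we get
$$Z_1\equiv[g_3]\otimes\big([-g_1/g_2]+[-g_2/g_1]\big)=AZ_3.$$
Permuting the $g_i$ gives $Z_i\equiv AZ_j$ for all $i\neq j$. Hence
$$Z_1\equiv Z_2\equiv Z_3\equiv AZ_1.\tag{6}$$

**Step 2: $\Gamma$ fixes $\overline W\otimes W'$ pointwise modulo $K$.** We have $[p]\otimes z(q)=Z_1$ for $(g_1,g_2,g_3)=(1-p,\,pq,\,p(1-q))$. So (6) shows that $A$ fixes every $[p]\otimes z(q)$ modulo $K$. If $g_2$ or $g_3$ equals $1$, replace $p$ by $p+t$ and specialize.

Thus $A$ acts trivially on the image of $\overline W\otimes(1-\sigma)\overline W$. This image is stable under $B$, so $BAB$ also acts trivially on it. The elements $A$ and $BAB$ generate $\Gamma$. Finally, $\iota\otimes\iota$ carries $\overline W\otimes(1-\sigma)\overline W$ onto $\overline W\otimes(1-\tau)\overline W$. This proves the claim.

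An element of $W^0\otimes W'$ is therefore congruent to its $\Gamma$-average, which is zero. So
$$W^0\otimes W'\subset K.\tag{7}$$

**Step 3: symmetry on $W'\otimes W'$.** Let $g_1+g_2+g_3+g_4=0$, with all $g_i$ and all $g_i+g_j$ nonzero. Put
$$Y=\iota z\Big(\frac{g_1}{g_1+g_4}\Big)\otimes z\Big(\frac{g_2}{g_2+g_3}\Big).$$
This is invariant under scaling and under $g_1\leftrightarrow g_4$. If we normalize $g_4=-1$, its first factor is $-(1-\tau)[1-g_1]$. Since $\sigma z(q)=-z(q)$, it follows that
$$Y=-(1+B)Z_1\equiv-2Z_1.$$
By (6), the class of $Y$ is symmetric in $g_1,g_2,g_3$. It is therefore symmetric in all four variables. Exchanging the pairs $(g_1,g_4)$ and $(g_2,g_3)$, and then applying $\iota\otimes\iota$, gives
$$\iota z(p)\otimes z(q)\equiv\iota z(q)\otimes z(p)\equiv z(q)\otimes\iota z(p).\tag{8}$$
This holds for generic $p,q$, and so for all $p,q\neq0,1$ by specialization.

Let $\xi\mapsto\xi^{\mathsf t}$ exchange the two tensor factors. We claim that
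$$\xi\equiv\xi^{\mathsf t}\qquad\text{for all }\xi\in W'\otimes W'.\tag{9}$$
The exchange normalizes $\Gamma$. By Step 2, the class of $\xi-\xi^{\mathsf t}$ is therefore unchanged when $\xi$ is replaced by a $\Gamma$-translate.

Using linearity and $\iota\otimes\iota$, we may assume that $\xi\in W'\otimes(1-\sigma)\overline W$. Replacing $\xi$ by $\frac12(1+B)\xi$, we may assume that $\xi\in(1-\tau)\overline W\otimes(1-\sigma)\overline W$. This space is spanned by the tensors $\iota z(p)\otimes z(q)$, so (9) follows from (8).

**Step 4: a variant of the Dynkin–Specht–Wever argument.** Choose bases of $W^0$ and $W'$, a finite subset $X$ of their union, and a linear form $\lambda$ on $\overline G$. By Ree's theorem,
$$f=\sum_{e_1,\dots,e_k\in X}\lambda([e_1|\cdots|e_k])\;e_1\cdots e_k$$
is a Lie polynomial in the free associative algebra on $X$.

Let $\delta$ be the derivation with $\delta e=e$ for $e\in X\cap W'$ and $\delta e=0$ for $e\in X\cap W^0$. Define a linear map by
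$$\theta(e_1\cdots e_n)=\mathrm{ad}(e_1)\cdots\mathrm{ad}(e_{n-1})(\delta e_n).$$
For Lie polynomials $P$ and $Q$ we have $\theta(PQ)=\mathrm{ad}(P)\,\theta(Q)$. By induction on the degree, $\theta=\delta$ on Lie polynomials.

Only monomials with $e_k\in W'$ contribute to $\theta(f)$. By (7), their coefficients vanish unless also $e_{k-1}\in W'$. By (9), the remaining coefficients are symmetric in $e_{k-1}$ and $e_k$, whereas $\mathrm{ad}(e_{k-1})(e_k)$ is antisymmetric. Hence $\delta f=\theta(f)=0$.

But $\delta$ multiplies each monomial by its number of letters in $W'$. So no such letter occurs in $f$. Since $X$ and $\lambda$ were arbitrary, the proposition follows. ∎

## 6. The Gangl formula and the proof of Theorem A

By Proposition 7, $S_3$ acts trivially on each letter of a word in $\overline G$. As letters of such words, $\{p,q,r,s\}$ and $\Phi(p_0,\dots,p_4)$ are therefore alternating in their points.

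**Proposition 8.** *For every $w\in\overline W^{\otimes(k-1)}$ and all distinct $p_0,\dots,p_4$, we have $[w|\Phi(p_0,\dots,p_4)]=0$ in $\overline G$.*

*Proof.* The first term of (5) now vanishes, and $\eta$ may be replaced by
$$\{u,v,b,a\}-\Phi(y,u,v,b,a).$$
Take $a=\infty$ and $b=0$. For any given $y\in F^\times$, the tensor $L\otimes\{x,y,a,b\}$ can be made equal, up to sign, to any prescribed tensor $w$ of letters. Fix $w$ and put
$$\varphi(y,u,v)=[w|\Phi(y,u,v,0,\infty)],\qquad y,u,v\in F^\times,\quad y\ne u\neq v.$$

By Lemma 6, $\varphi$ is a signed sum of words that depend on $v$ only through the single letter $\{u,v,\infty,0\}=[1-v/u]$. Replacing $v$ by $u-v$ turns this letter into $[v/u]$. So Proposition 7 gives
$$\varphi(y,u,u-v)=-\varphi(y,u,v).$$
Since $\varphi$ is antisymmetric in $y$ and $v$, the same holds in the first argument. Hence
$$\varphi(u-y,u,u-v)=\varphi(y,u,v).$$

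On the other hand, the projective transformation $s\mapsto u-s$ gives
$$\varphi(u-y,u,u-v)=[w|\Phi(y,0,v,u,\infty)]=-\varphi(y,u,v).$$
Thus $\varphi=0$. ∎

**Proof of Theorem A.** By Proposition 8 and (2), the five-term relation holds in every position. By (F2) and (F4), the map $W^{\otimes k}\to\overline G$ therefore induces a surjection
$$\mathrm{CoLie}_k(\mathcal B_2)\to\overline G.$$
Since $\mathrm{Li}_2(1)=0$ in $\mathcal B_2$, the map $\overline\Delta^{[k-1]}$ factors through $\overline G$. By (F4), the composite
$$\mathrm{CoLie}_k(\mathcal B_2)\to\overline G\to\mathrm{CoLie}_k(\mathcal B_2)$$
is a nonzero scalar. Both maps are therefore isomorphisms. ∎

## 7. The Nielsen formula in weight 8

We return to $G$, where letters equal to $1$ must be kept. We first show that most of them cancel in (1).

**Lemma 9.** *The element $T(p)\in G$ is unchanged if we make both of the following changes:*

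* *discard the quadrangulations containing a quadrangle with exactly three distinct points;*
* *give each quadrangle of the form $(x,y,x,y)$ an extra factor $-1$.*

*Proof.* We may assume that $p$ has no collapsed side. Let $S$ be the set of points occurring in $p$. Consider the quiver on $S\times\{0,1\}$ with one arrow $(x,\varepsilon)\to(y,1-\varepsilon)$ whenever $x\ne y$. Write $(x,y,\dots)_\varepsilon$ for a path starting at $(x,\varepsilon)$.

For $a\in F^\times$, define a derivation of the path algebra that kills the vertices and satisfies
$$D_a(x,y)_\varepsilon=(-1)^\varepsilon\sum(x,u,v,y)_\varepsilon.$$
The sum runs over the paths with $\mathrm{cr}(x,u,v,y)^{(-1)^\varepsilon}=a$. Applying $D_a$ glues one quadrangle onto a side. Hence $T(p)$ is the coefficient of $(p_0,\dots,p_{2k+1})_0$ in
$$\sum_{a_1,\dots,a_k}D_{a_k}\cdots D_{a_1}(p_0,p_{2k+1})_0\otimes[a_1|\cdots|a_k].$$
By Ree's theorem, the operator here is a Lie polynomial of degree $k\ge2$ in the $D_a$. It is unchanged if we subtract from $D_1$ an operator that commutes with every $D_a$.

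Consider the usual moment map element of a doubled quiver,
$$\mu=\sum(x,y,x)_0-\sum(x,y,x)_1.$$
Rotating the four arguments of $\mathrm{cr}$ inverts it. So the terms of $D_a\mu$ coming from first arrows cancel those coming from second arrows, and $D_a\mu=0$. Thus $\mathrm{ad}\,\mu$ commutes with every $D_a$. Moreover
$$\mathrm{ad}(\mu)(x,y)_\varepsilon=(-1)^\varepsilon\Big(\sum_u(x,u,x,y)_\varepsilon+\sum_v(x,y,v,y)_\varepsilon\Big).$$
Now $\mathrm{cr}(x,u,v,y)=1$ exactly when $v=x$ or $u=y$. Therefore
$$(D_1-\mathrm{ad}\,\mu)(x,y)_\varepsilon=-(-1)^\varepsilon(x,y,x,y)_\varepsilon,$$
which is the stated rule. ∎

Define $E(g_1,\dots,g_n)\in W^{\otimes(n-1)}$ recursively. Let $E(g_1)$ be the empty tensor, and with $g=g_1+\dots+g_n$ put
$$E(g_1,\dots,g_n)=\Big[\frac{g-g_1}{g}\Big]\otimes E(g_2,\dots,g_n)+\Big[\frac{g-g_n}{g}\Big]\otimes E(g_1,\dots,g_{n-1}).$$

**Lemma 10.** *For independent variables $g_i$, we have $[E(g_1,\dots,g_{k+1})]=0$ in $G$.*

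*Proof.* Apply (3) to $(x_0,\infty,x_1,\infty,\dots,\infty,x_{k+1})$, where $g_i=x_i-x_{i-1}$. The $x_i$ are distinct. So by Lemma 9, only quadrangles containing at most one $\infty$ count. A term omitting some $x_i$ vanishes, because it has $k+1$ vertices $\infty$ and only $k$ quadrangles.

Now omit the $\infty$ between $x_j$ and $x_{j+1}$. Each quadrangle then contains exactly one $\infty$, together with both of its neighbours. The root quadrangle is therefore $(x_0,\infty,x_1,x_{k+1})$ or $(x_0,x_k,\infty,x_{k+1})$. Its cross-ratio is $(g-g_1)/g$ or $(g-g_{k+1})/g$ respectively.

The remaining polygon has the same form and starts at an even position. So the quadrangulations correspond to the ways of shrinking the interval $[0,k+1]$ to $[j,j+1]$, one endpoint at a time. All omitted positions are odd, and summing over $j$ gives $-[E(g_1,\dots,g_{k+1})]$. ∎

**From now on $k=4$.**

**Lemma 11.** *In $G$ we have*
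$$[c|p|q|1]=[c\,|\,(pq)^{-1}|\,q\,|\,1].\tag{10}$$
*Moreover, every word with at least two letters equal to $1$ vanishes.*

*Proof.* Put $H(g_1,\dots,g_5)=[(g-g_5)/g\,|\,E(g_1,\dots,g_4)]$. Lemma 10 says that $H$ changes sign under a cyclic shift of its five arguments. Since five is odd, $H=0$. The letter $(g-g_5)/g$ is independent of $g_1,\dots,g_4$, so
$$[c\,|\,E(g_1,g_2,g_3,g_4)]=0\qquad\text{for all }c.\tag{11}$$

We specialize one argument of $E$ to zero. With $s=h/(h+h')$, the recursion gives
$$E(h,h',0)=[1-s|1]+[1|z(s)],\quad E(h,0,h')=[z(s)|1],\quad E(0,h,h')=[1|z(s)]+[s|1].$$
Let $g_1+g_2+g_3=1$, and put $\alpha=g_2+g_3$ and $\beta=g_1+g_2$. Then (11) gives the four identities
$$\begin{aligned}
[c|\alpha|E(g_2,g_3,0)]+[c|1|E(g_1,g_2,g_3)]&=0,\\
[c|\alpha|E(g_2,0,g_3)]+[c|\beta|E(g_1,g_2,0)]&=0,\\
[c|\alpha|E(0,g_2,g_3)]+[c|\beta|E(g_1,0,g_2)]&=0,\\
[c|1|E(g_1,g_2,g_3)]+[c|\beta|E(0,g_1,g_2)]&=0.
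\end{aligned}$$
The first two minus the last two give
$$2\,[c|\alpha|g_3/\alpha|1]=2\,[c|\beta|g_1/\beta|1].$$
Put $n_c(x,y)=[c|x|y/x|1]$. This identity and the inversion in (F2) read
$$n_c(x,y)=n_c(1-y,1-x),\qquad n_c(x,y)=n_{1/c}(1/x,1/y).\tag{12}$$
Apply them alternately, five times in all:
$$(x,y)\mapsto(1-y,1-x)\mapsto\Big(\tfrac1{1-y},\tfrac1{1-x}\Big)\mapsto\Big(\tfrac x{x-1},\tfrac y{y-1}\Big)\mapsto\Big(1-\tfrac1x,1-\tfrac1y\Big)\mapsto\Big(\tfrac1y,\tfrac1x\Big).$$
Thus $n_c(x,y)=n_c(1/y,1/x)$, which is (10).

Setting $x=1$ in the first identity of (12) gives $[c|1|y|1]=0$.

Setting $g_3=0$ in the third of the four identities gives $2[c|g_2|1|1]+[c|1|z(g_1)|1]=0$. Hence $[c|p|1|1]=0$.

The shuffle of $[1]$ with $[p|q|1]$ gives
$$[1|p|q|1]+[p|1|q|1]+2[p|q|1|1]=0,$$
so $[1|p|q|1]=0$. By (2), these three cases imply the last assertion. ∎

**Lemma 12.** *In $G$ we have $[c|p|q|1]=-[c|q|p|1]$.*

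*Proof.* Let $c_0,\dots,c_5$ alternate between $0$ and $\infty$, and let $x_0,\dots,x_3$ be independent variables. Put
$$P=(x_0,x_1,x_2,x_3,c_5,\dots,c_0).$$

First we show that $T(P)=0$. Deform a vertex $0$ in position $i$ to $t^i$, and a vertex $\infty$ in position $i$ to $t^{-i}$. By Lemmas 1 and 2, $T(P)$ is the specialization of a signed sum of correlators. Each has nine entries, and each vertex occurs among them at most twice.

If some entry has a pole, the specialization has at most two nonzero entries. Otherwise the first entry is a unit and the last five tend to zero, so the specialization has at most four nonzero entries. In both cases it vanishes in $G$ by (F1).

Now compute $T(P)$ by Lemma 9. By Lemma 4(1), every contributing quadrangulation contains a quadrangle with vertices alternating between $0$ and $\infty$. By Lemma 11, we may assume that it contains exactly one.

A diagonal joining two $c$'s cuts off only quadrangles of this kind. So the quadrangle in question is $(c_{j+3},c_{j+2},c_{j+1},c_j)$ for some $j\in\{0,1,2\}$. Its letter, with the extra sign, is $-(-1)^j[1]$.

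By Lemma 4(2), the rest of the quadrangulation is the ladder $\Lambda(x_0,\dots,x_3)=\ell_1\otimes\ell_2\otimes\ell_3$. The extra quadrangle is attached to the one with letter $\ell_{j+1}$. Thus $-T(P)$ equals
$$\big([\ell_1|1|\ell_2|\ell_3]+[\ell_1|\ell_2|1|\ell_3]+[\ell_1|\ell_2|\ell_3|1]\big)-\big([\ell_1|\ell_2|1|\ell_3]+[\ell_1|\ell_2|\ell_3|1]\big)+[\ell_1|\ell_2|\ell_3|1].$$
The three cross-ratios are independent variables. Hence, for all $c,p,q$,
$$[c|1|p|q]+[c|p|q|1]=0.\tag{13}$$

By (2),
$$[c|1|p|q]=[c|q|p|1]+[q|c|p|1]+[q|p|c|1].$$
Put $\Sigma(c,p,q)=[c|p|q|1]+[c|q|p|1]$. Then (13) reads $\Sigma(c,p,q)=-\Sigma(q,c,p)$. Applying this three times gives $\Sigma=0$. ∎

**Proof of Theorem B.** Fix $c$ and put $\nu(p,q)=[c|p|q|1]$. By (10) and Lemma 12,
$$\nu(p,q)=-\nu\big(q,(pq)^{-1}\big).$$
The substitution $(p,q)\mapsto(q,(pq)^{-1})$ has order three. So $\nu=-\nu$, and $\nu=0$. Thus $\mathcal N_4\subset\mathcal D_3\mathcal L_8$, and Theorem A gives the stated isomorphism. ∎
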